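\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\defin}[1]{\emph{\textbf{#1}}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cantor}{\{0,1\}^\N}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\halt}{\emptyset'}
\newcommand{\leT}{\leq_T}
\newcommand{\nleT}{\nleq_T}
\newcommand{\ltT}{<_T}
\newcommand{\eqT}{\equiv_T}
\newcommand{\res}[1]{\mathbin\upharpoonright_{#1}}
\newcommand{\dg}[1]{\mathbf{#1}}

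\title{On degree-invariant solutions to Post's problem\\ for the sets that have programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The classical solutions to Post's problem may send two sets of the same Turing degree to sets of different degrees. Sacks asked whether this can be avoided. We show that it can when the inputs are computably enumerable. There is a computable map on indices, well defined on degrees, that sends every incomplete c.e.\ degree to a strictly larger incomplete one. There is also a single operator in the sense of Sacks that is a degree-invariant solution on every degree below $\dg 0'$, and more generally on every degree that meets some $\Pi^0_2$ class in exactly one point. The proofs exploit an idea of Hoyrup and Rojas: a program bounds the size of the shortest equivalent program, and so provides a finite list of candidates for it. We do not settle the question for arbitrary sets.
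\end{abstract}

\section{Introduction}

Post \cite{Pos44} asked for a computably enumerable (c.e.) set that is neither computable nor complete, and Friedberg \cite{Fri57} and Muchnik \cite{Muc56} built one. Their solution can be turned into a procedure that lifts a given set to a strictly higher degree. There are two ways of doing so, according to how the set is presented.

In the first one the set is c.e.\ and is given by a \emph{program}. The proof of Sacks' Density Theorem \cite{Sac64} yields a computable function $g$ such that $W_e\ltT W_{g(e)}\ltT\halt$ whenever $W_e$ is incomplete. In the second one the set is given as an \emph{oracle}. Write $J_d(X)=X\oplus W_d^X$ and call such a map an \defin{operator}. The relativized Friedberg--Muchnik construction yields an operator $J$ such that, for all $X$,
\begin{equation}\tag{S1}\label{S1}
X\ltT J(X)\ltT X'.
\end{equation}
Both constructions react to accidents of the presentation, such as the order in which elements appear, so nothing makes them well defined on degrees. Sacks \cite{Sac66} asked whether some operator satisfies, for all $X$ and $Y$, both \eqref{S1} and
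\begin{equation}\tag{S2}\label{S2}
X\eqT Y\implies J(X)\eqT J(Y).
\end{equation}

The results we know on this question are all negative, and Table \ref{known} lists the main ones. Lachlan \cite{Lac75} ruled out operators for which the reductions between $J(X)$ and $J(Y)$ can be found from those between $X$ and $Y$. Steel \cite{Ste82} and Slaman and Steel \cite{SS88} extended this to all definable uniformly invariant functions, and the latter also treated Borel order-preserving ones. Downey and Shore \cite{DS97} showed that a solution would be low$_2$ or high$_2$ on a cone. Martin's conjecture implies that there is no solution (see \cite{MSS16}, and \cite{LS25} for later progress). Bard \cite{Bar20} and Bard and Lutz (see \cite{Lut21}) found that some of the obstructions to uniform invariance are already present inside a single degree.

\begin{table}[ht]
\caption{Known obstructions to a degree-invariant solution.}\label{known}
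\begin{center}
\begin{tabular}{|l|c|c|}\hline
Additional requirement & Solution on all sets & Reference\\ \hline
Uniformly invariant & none & Lachlan\\ \hline
Order-preserving & none & Slaman--Steel\\ \hline
Neither low$_2$ nor high$_2$ on a cone & none & Downey--Shore\\ \hline
\end{tabular}
\end{center}
\end{table}

These results leave open the case in which Post's problem was first posed.

\begin{center}
\emph{Does Post's problem have a degree-invariant solution on the c.e.\ sets?}
\end{center}

The obvious invariant maps do not answer it. For instance $\dg a\mapsto\dg a\vee\dg c$ fixes $\dg c$ if $\dg c$ is incomplete, and is constantly $\dg 0'$ otherwise. More elaborate invariant maps come from the theorem of Ianovski, Miller, Ng and Nies \cite{IMNN14} that Turing equivalence of c.e.\ sets is a universal $\Sigma^0_4$ equivalence relation, but that theorem does not compare the value with the argument.

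Our starting point is the work of Hoyrup and Rojas \cite{HR17}. They show that, for semideciding properties of an object, a program is worth exactly the object together with an upper bound on its Kolmogorov complexity. The bound gives a finite list of candidate programs. Their proof plays against this list with self-referential programs that follow one object until some event is observed, and then switch to a candidate. We carry this method from objects to their Turing degrees, and obtain a positive answer.

\bigskip
\noindent\textbf{Theorem A.} \emph{There is a computable function $f$ such that $W_e\eqT W_i$ implies $W_{f(e)}\eqT W_{f(i)}$, and $W_e\ltT W_{f(e)}\ltT\halt$ for every incomplete $W_e$.}
\bigskip

An oracle comes with no bound on its complexity. However the same switching device allows an operator to look for one, which answers the question in the form given to it by Sacks.

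\bigskip
\noindent\textbf{Theorem B.} \emph{There is an operator that satisfies \eqref{S1} for all sets and \eqref{S2} for all sets of c.e.\ degree.}
\bigskip

Theorem B relies on an effective list of the c.e.\ sets. There is no such list of the sets below $\halt$, because one cannot tell which descriptions determine a single set. We remove the need for a list with a counting argument. Call a degree \defin{nameable} if some $\Pi^0_2$ class contains exactly one set of that degree. This covers all the degrees below $\dg 0'$, all the degrees between $\dg 0^{(\alpha)}$ and $\dg 0^{(\alpha+1)}$ for computable $\alpha$, and continuum many others.

\bigskip
\noindent\textbf{Theorem C.} \emph{There is an operator that satisfies \eqref{S1} and \eqref{S2} for all sets of nameable degree, and in particular for all sets computable from $\halt$.}
\bigskip

We know of no earlier positive result of this kind. In particular, Lachlan's theorem remains true on the degrees below $\dg 0'$, but becomes false there once uniformity is dropped. The nameable degrees contain no cone, so our results are compatible with Martin's conjecture, and they do not decide Sacks' question for all sets. Table \ref{new} gives the resulting picture.

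\begin{table}[ht]
\caption{Existence of operators that solve Post's problem on a given class of degrees.}\label{new}
\begin{center}
\begin{tabular}{|l|c|c|c|}\hline
Degrees & Uniformly invariant & Order-preserving & Invariant\\ \hline
Below $\dg 0'$ & no & no & \textbf{yes}\\ \hline
Nameable & no & no & \textbf{yes}\\ \hline
All & no & no & ?\\ \hline
\end{tabular}
\end{center}
\end{table}

We use the method of \cite{HR17} rather than its theorems, since the events we must react to are far from being c.e. Our replacement for their switching programs is a variant of the construction behind Yates' index set theorems \cite{Yat66,Yat69}. It is built from Sacks' preservation and coding strategies \cite{Sac64} and Lerman's pinball machine \cite{Ler73} (see \cite{Soa87}), and we prove it in full. Consulting smaller indices in order to respect an equivalence relation is also a known device, used for instance in \cite{CHM12} and, for provable equivalence, in \cite{SV14}. Day and Marks \cite{DM20} obtain non-uniformly invariant functions in a different way, from a conjectural decomposition of Turing equivalence.

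Section \ref{sec_background} fixes the notation. Section \ref{sec_main} contains the switching construction and Theorem A. Section \ref{sec_operators} treats operators and proves Theorems B and C. Section \ref{sec_limits} shows what cannot be added to these results, and Section \ref{sec_future} lists some remaining questions.

\section{Background}\label{sec_background}

\subsection{Notation}

We identify subsets of $\N$ with points of $\cantor$. The Turing functionals are $\Phi_e$, and $W_e^X$ is the domain of $\Phi_e^X$. For a c.e.\ set $A$, we write $A[s]$ for the finite part enumerated before stage $s$. A computation of at most $s$ steps only reads its oracle below $s$. The \defin{use} of a computation with oracle $A$ or $A\oplus D$ is the least $u$ such that it only tests numbers below $u$ for membership in these sets.

A class $\P\subseteq\cantor$ is $\Pi^0_2$ if and only if it has the form $\{X:\Lambda^X\text{ is total}\}$ for a functional $\Lambda$, and one passes effectively from a $\Pi^0_2$ definition to such a $\Lambda$. We use the Recursion Theorem with parameters, in the following form: from an index of a total computable $h$ one can compute $d$ such that $W_d^X=W_{h(d)}^X$ for every $X$.

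\subsection{Translations and names}

For $p=\langle a,b\rangle$ we write $p\cdot X=Y$ if $\Phi_a^X=Y$ and $\Phi_b^Y=X$. If there is no such set $Y$ then $p\cdot X$ is undefined. We call $p$ a \defin{translation}. The following facts are immediate.
\begin{itemize}
\item $X\eqT Y$ if and only if $p\cdot X=Y$ for some $p$.
\item If $\P$ is $\Pi^0_2$ then so is $\{X: p\cdot X\text{ is defined and belongs to }\P\}$, uniformly in $p$ and $\P$. We abbreviate this condition to $p\cdot X\in\P$.
\item There is a total computable function $c$ such that
\begin{equation}\label{compose}
p\cdot X=Y\ \text{ and }\ p'\cdot X=Z\quad\implies\quad c(p,p')\cdot Y=Z.
\end{equation}
\end{itemize}

A $\Pi^0_2$ definition of a singleton plays the role of a program for its member. Such members have nameable degree, and there are many of them.

\begin{example}\label{ex_rea}
The singletons $\{W_e\}$ are uniformly $\Pi^0_2$. The relation $Y=J_d(X)$ is $\Pi^0_2$, and $X$ is the even part of $Y$. Hence the singletons $\{J_{d_n}(\cdots J_{d_1}(\emptyset)\cdots)\}$ are also $\Pi^0_2$, uniformly in $n,d_1,\ldots,d_n$. Their members are the $n$-REA sets.
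\end{example}

\begin{example}\label{ex_delta}
Assume that $\{X\}$ is $\Pi^0_2$ and $X\leT Y\leT X'$. By the Limit Lemma there is $a$ such that $Y(x)=\lim_t\Phi_a^X(x,t)$ for all $x$. The set $X\oplus Y$ is the only $X_1\oplus X_2$ such that $X_1=X$ and $\forall x\,\forall s\,\exists t>s\ \Phi_a^{X_1}(x,t)=X_2(x)$, which is a $\Pi^0_2$ condition. So $Y$ has nameable degree. This applies to $X=\emptyset$, and to $X=\emptyset^{(\alpha)}$ for every computable ordinal $\alpha$, as these sets are $\Pi^0_2$ singletons \cite{Sac90}.
\end{example}

\begin{example}
Jockusch and Soare \cite{JS72} built a perfect $\Pi^0_1$ class whose members are pairwise Turing incomparable. All of them have nameable degree.
\end{example}

\section{Main results}\label{sec_main}

We first explain the idea. If one could compute the least index of a set of the same degree as $W_e$, then applying any solution to that index would be invariant. This index cannot be computed, but $e$ is an upper bound for it, so it belongs to a known finite list.

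In \cite[Lemma 3.1]{HR17} such a list is handled by programs that switch to a candidate when a c.e.\ event occurs. Our event is ``some $i<e$ has the same degree as $e$''. It is $\Sigma^0_3$ relative to $W_e$, so it is never observed at a finite stage. Nevertheless one can react to it, because only the \emph{degree} of the output has to switch. Moreover we do not have to find the best candidate. Any shorter one will do, since its output is built by the same rule.

\subsection{Switching up to Turing degree}

\begin{definition}
Let $A$ be a c.e.\ set. A \defin{link} is a pair $(\Lambda,C)$ made of a functional $\Lambda$ and a c.e.\ set $C$, called its \defin{target}. The link is \defin{live} if $\Lambda^A$ is total, and \defin{dead} otherwise.
\end{definition}

Any $\Pi^0_2$ condition on $A$ can thus serve as the condition for a link to be live. All the priority arguments of this paper are contained in the next lemma.

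\begin{lemma}[Switching Lemma]\label{lem_switch}
From an index of a c.e.\ set $A$ and an index of a computable sequence of links $(\Lambda_n,C_n)_{n\in\N}$, one can compute an index of a c.e.\ set $D$ with the following properties, provided that $\halt\nleT A$:
\begin{enumerate}
\item[i)] if $n$ is the first live link, then $A\oplus D\eqT A\oplus C_n$;
\item[ii)] if every link is dead, then $A\ltT A\oplus D\ltT\halt$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first obtain \emph{i)} and the following weakening of \emph{ii)}:
\begin{enumerate}
\item[\emph{ii$'$)}] if every link is dead, then $\halt\nleT A\oplus D$.
\end{enumerate}

\noindent\textbf{Balls.} A \emph{ball of rank $n$} is a number $x=\langle n,y,\sigma\rangle$, where $\sigma$ is a binary string such that $\Lambda_n^\sigma(z)$ converges in at most $|\sigma|$ steps for all $z\leq y$. It is \emph{released} at the first stage $s\geq x$, if any, such that $\sigma$ is a prefix of $A[s]$ and $y\in C_n[s]$. Let $B_n$ be the set of balls of rank $n$ that are eventually released.

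If $\sigma$ is a prefix of $A$, then the ball is in $B_n$ exactly when $y\in C_n$. If it is not, then $A$ computes a stage after which $A\res{|\sigma|}$ no longer changes, and the ball cannot be released later. Hence $B_n\leT A\oplus C_n$. If link $n$ is live, then for each $y$ one finds from $A$ a ball $\langle n,y,\sigma\rangle$ in which $\sigma$ is a prefix of $A$. If link $n$ is dead, then such balls exist for finitely many $y$ only. Therefore
\begin{equation}\label{columns}
A\oplus B_n\eqT A\oplus C_n\ \text{ if link $n$ is live},\qquad B_n\leT A\ \text{ if link $n$ is dead}.
\end{equation}

\noindent\textbf{Gates.} There is a gate for each $g\in\N$. At stage $s$, three things happen in this order.
\begin{itemize}
\item Each gate $g$ sets a restraint $r_g(s)$, as described below.
\item Each ball $x$ that waits at a gate $g$ with $x\geq r_g(s)$ \emph{passes} this gate. It then waits at gate $g-1$, or is enumerated into $D$ if $g=0$.
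\item Each ball of rank $n$ released at this stage starts waiting at gate $2n$.
\end{itemize}

The restraint $r_{2n+1}(s)$ is the largest $y\leq s$ such that, for all $z<y$, the computation $\Lambda_n^{A[s]}(z)$ converges in at most $s$ steps, and $A[s]$ and $A[s+1]$ agree below its use.

Gate $2n$ maintains a list, initially empty, whose entries are computations of $\Phi_n$ on inputs $0,\ldots,y-1$, for some $y$. An entry of use $u$ made at stage $t$ is \emph{broken} at stage $s$ if $A[s]\res u\neq A[t]\res u$ or $D[s]\res u\neq D[t]\res u$. At stage $s$ the list is updated as follows.
\begin{itemize}
\item If some entry is broken, delete the first such entry and all the later ones.
\item Otherwise, append the computation $\Phi_n^{A[s]\oplus D[s]}(y)$, provided that it converges in at most $s$ steps and that the values of the resulting list form a prefix of $\halt[s]$.
\end{itemize}
Then $r_{2n}(s)$ is the largest use in the list, or $0$ if the list is empty. An entry that is never deleted is \emph{permanent}. It is then a true computation of $\Phi_n^{A\oplus D}$.

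Only finitely many balls have been released at any stage, so $D$ is c.e., uniformly in the data. Call gate $g$ \emph{harmless} if $\liminf_s r_g(s)<\infty$. Only finitely many balls wait forever at a harmless gate.

\medskip
\noindent\textbf{Claim 1.} \emph{If link $n$ is dead then gate $2n+1$ is harmless. If it is live then $A$ computes, for each $x$, a stage from which on $r_{2n+1}(s)>x$.}

Suppose that $r_{2n+1}(s)>z$ for all $s\geq s_0$. The computation $\Lambda_n^{A[s_0]}(z)$ then survives from each stage to the next, so $\Lambda_n^A(z)$ converges. This proves the first part. For the second one, find a stage $s_0>x$ such that $\Lambda_n^A(0),\ldots,\Lambda_n^A(x)$ converge in at most $s_0$ steps and $A[s_0]$ agrees with $A$ below their uses.

\medskip
\noindent\textbf{Claim 2.} \emph{If $\Phi_n^{A\oplus D}\neq\halt$ then gate $2n$ is harmless.}

Suppose that every input gets a permanent entry. Then entries are appended at infinitely many stages $s$, and at these stages the list agrees with $\halt[s]$. So $\Phi_n^{A\oplus D}=\halt$, contrary to the assumption. Let then $y$ be the least input with no permanent entry. An entry is never deleted and replaced at the same stage, so at infinitely many stages the list consists of the $y$ permanent entries only. The restraint takes the same value at all these stages.

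\medskip
\noindent\textbf{Claim 3.} \emph{If the links below $n$ are dead and the gates below $2n$ are harmless, then $\Phi_n^{A\oplus D}\neq\halt$.}

Assume that $\Phi_n^{A\oplus D}=\halt$. We first check by induction that every input $y$ gets a permanent entry. Take a stage by which the entries below $y$ are permanent, $\halt\res{y+1}$ has settled, and the true computation on $y$ has appeared with its oracle settled below its use. If the entry for $y$ is never missing afterwards, it is permanent. If it is missing, then the true computation is appended at the next stage and is never broken.

Let $R$ be the finite set of balls that wait forever at a gate below $2n$. Given $y$, search for a stage $s$ at which the updated list has entries for $0,\ldots,y$, of largest use $u$, such that before any ball moves at that stage:
\begin{enumerate}
\item[(a)] $A[s]\res u=A\res u$;
\item[(b)] every $x<u$ in $B_0\cup\cdots\cup B_{n-1}$ belongs to $D[s]\cup R$;
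\item[(c)] every ball $x<u$ that waits at a gate below $2n$ belongs to $R$.
\end{enumerate}
By \eqref{columns}, $A$ can decide these conditions. They hold for the permanent entries at every large enough stage, because there are finitely many balls below $u$ and each one moves finitely often. So the search ends.

We show that the entries found are permanent. As long as they stay in the list, $r_{2n}\geq u$, so no ball below $u$ passes gate $2n$. Consider a ball $x<u$ outside $D[s]$. If $x\in R$, it never enters $D$. If $x\notin R$ has rank below $n$, it is never released, by (b). If $x\notin R$ has rank at least $n$, then by (c) it still has to pass gate $2n$. So $D\res u$ does not change while the entries stay in the list. By (a), none of them is ever broken.

The value found for $y$ is therefore $\Phi_n^{A\oplus D}(y)=\halt(y)$. Thus $\halt\leT A$, a contradiction.

\medskip
\noindent\textbf{Proof of \emph{i)} and \emph{ii$'$)}.} By induction on $n$, the three claims show the following. If the links below $n$ are dead, then the gates $0,\ldots,2n$ are harmless and $\Phi_n^{A\oplus D}\neq\halt$. This gives \emph{ii$'$)}.

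Now let $n$ be the first live link, and let $R$ be the finite set of balls that wait forever at one of the gates $0,\ldots,2n$. For $m\leq n$, the balls of rank $m$ in $D$ are exactly those of $B_m\setminus R$. By \eqref{columns}, we get $C_n\leT A\oplus D$, and $A\oplus C_n$ decides which balls of rank at most $n$ are in $D$. A ball $x$ of rank above $n$ has to pass gate $2n+1$. By Claim 1, $A$ computes a stage after which it cannot. Then $x\in D$ if and only if $x$ has passed that gate by this stage and $x\notin R$. Hence $D\leT A\oplus C_n$, which proves \emph{i)}.

\medskip
\noindent\textbf{Proof of \emph{ii)}.} We run the construction on a longer sequence of links. By the Recursion Theorem, this sequence may refer to an index of the resulting set $D$. At position $2n$ put the given link $n$. At position $2j+1$ put a link with target $\halt$ that is live exactly when $\Phi_j^A$ is the characteristic function of $D$. This is a $\Pi^0_2$ condition on $A$.

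The first live link of the new sequence cannot have an odd position. Indeed we would have $D\leT A$, and $\halt\leT A\oplus D$ by \emph{i)}, whence $\halt\leT A$. So if one of the given links is live, the first such link is also the first live link of the new sequence, and \emph{i)} still holds. If all the given links are dead, then all the new ones are dead too. This means that $D\nleT A$, and \emph{ii$'$)} gives $A\oplus D\ltT\halt$.
\end{proof}

\begin{remark}\label{rem_relative}
The proof goes through unchanged when every computation has access to an oracle $X$ and $\halt$ is replaced by $X'$. The index that it produces does not depend on $X$. We need this for $A=\emptyset$ only, where the hypothesis becomes $X'\nleT X$ and is always true. The statement is then the following. From uniformly $\Pi^0_2$ classes $\Q_n$ and a computable sequence of indices $a_n$, one can compute $d$ such that for every $X$:
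\begin{enumerate}
\item[i)] if $n$ is least such that $X\in\Q_n$, then $J_d(X)\eqT J_{a_n}(X)$;
\item[ii)] if $X$ belongs to no $\Q_n$, then $X\ltT J_d(X)\ltT X'$.
\end{enumerate}
\end{remark}

\subsection{An invariant solution on programs}

We can now prove Theorem A.

\begin{theorem}\label{thm_programs}
There is a uniformly c.e.\ sequence $(V_e)_{e\in\N}$ such that for all $e$ and $i$:
\begin{enumerate}
\item[i)] $W_e\leT V_e$, and $W_e\ltT V_e\ltT\halt$ if $W_e$ is incomplete;
\item[ii)] if $W_e\eqT W_i$ then $V_e\eqT V_i$.
\end{enumerate}
\end{theorem}

\begin{proof}
We compute an index of $V_e$ by recursion on $e$. Apply Lemma \ref{lem_switch} to $A=W_e$ and the following links. For $i<e$, link $\langle i,p\rangle$ has target $V_i$ and is live exactly when $p\cdot W_e=W_i$. For $i\geq e$ it is dead and has an empty target. Let $D$ be the resulting set and put $V_e=W_e\oplus D$.

If $W_e$ is complete then so is $V_e$, so both statements hold for complete sets. Let $\dg a$ be an incomplete c.e.\ degree, and let $m$ be least such that $W_m\in\dg a$. For $e=m$ every link is dead, so $W_m\ltT V_m\ltT\halt$.

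It remains to show that $V_e\eqT V_m$ whenever $W_e\in\dg a$, which we do by induction on $e$. If $e>m$, then $\langle m,p\rangle$ is live for some $p$. So there is a first live link $\langle i,p'\rangle$, and it satisfies $i<e$ and $W_i\in\dg a$. Since $W_e\eqT W_i\leT V_i$, we get
\[
V_e\eqT W_e\oplus V_i\eqT V_i\eqT V_m.\qedhere
\]
\end{proof}

Apart from enumerating $W_e$, the number $e$ serves only as a bound for $m$. The resulting map on degrees can also be evaluated by an operator.

\begin{corollary}
There is an operator $J$ such that, for every set $X$ of incomplete c.e.\ degree, $J(X)$ has incomplete c.e.\ degree, this degree is strictly above that of $X$, and it depends only on the degree of $X$.
\end{corollary}

\begin{proof}
Apply Remark \ref{rem_relative} with $\Q_{\langle e,p\rangle}=\{X:p\cdot X=W_e\}$, and with $a_{\langle e,p\rangle}$ an index that enumerates $V_e$ whatever the oracle. If $X$ has c.e.\ degree, then $J(X)\eqT X\oplus V_e\eqT V_e$ for some $e$ such that $W_e\eqT X$.
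\end{proof}

\section{Invariant operators}\label{sec_operators}

In Theorem \ref{thm_programs} each program hands the task to a shorter one, until the shortest is reached. An operator can do the same, but it has to change its oracle along the way. We first describe this mechanism in general.

\subsection{Networks}

\begin{definition}
A \defin{network} consists of a computable set of \emph{states} and, for each state $q$, a sequence of \emph{arrows}, computable uniformly in $q$. An arrow is a triple $(\Q,p,q')$ made of (an index of) a $\Pi^0_2$ class, a translation and a state.

A \defin{position} is a pair $(X,q)$ where $X$ is a set. An arrow $(\Q,p,q')$ of $q$ is \defin{available} at $(X,q)$ if $X\in\Q$ and $p\cdot X$ is defined. The first available arrow leads to the next position $(p\cdot X,q')$. If no arrow is available, the position is \defin{terminal}. The sequence of positions obtained from $(X,q)$ in this way is its \defin{run}.
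\end{definition}

Finite lists of arrows are allowed, as they can be padded with arrows whose class is empty. All the sets that occur in a run have the same degree.

\begin{lemma}\label{lem_network}
For every network there are operators $J^q$, one for each state, with the following property. If the run of $(X,q)$ is finite and ends at $(Z,q')$, then
\[
J^q(X)\eqT J^{q'}(Z)\qquad\text{and}\qquad X\ltT J^q(X)\ltT X'.
\]
\end{lemma}

\begin{proof}
We define a computable function $d$ and put $J^q=J_{d(q)}$. By the Recursion Theorem we may use an index of $d$ in its definition.

Let $(\Q,p,q')$ be the $n$-th arrow of $q$, with $p=\langle a,b\rangle$. Let $\Q_n$ be the class of sets $X$ such that this arrow is available at $(X,q)$. Let $a_n$ be the index that, with oracle $X$, first computes $d(q')$ and then enumerates $W_{d(q')}$ relative to $\Phi_a^X$. The index $a_n$ can be written down without running $d$. Let $d(q)$ be the index given by Remark \ref{rem_relative} for these data. Then $d$ is total.

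If the next position after $(X,q)$ is $(Y,q')$, part i) of the remark gives $J^q(X)\eqT X\oplus W^Y_{d(q')}\eqT J^{q'}(Y)$. If $(Z,q')$ is terminal, part ii) gives $Z\ltT J^{q'}(Z)\ltT Z'$. The lemma follows by induction on the length of the run.
\end{proof}

Thus it is enough to design a network in which all the runs that start in a given degree end at the same position. By Example \ref{ex_rea}, the next statement contains Theorem B, and extends it to the $n$-REA degrees for all $n$ at once.

\begin{theorem}\label{thm_list}
Let $(\P_i)_{i\in\N}$ be uniformly $\Pi^0_2$ classes with at most one member each. There is an operator that satisfies \eqref{S1} for all sets, and \eqref{S2} for all sets that have the degree of a member of some $\P_i$.
\end{theorem}

\begin{proof}
The states are the natural numbers and $\infty$. For each $i<q$ and each $p$, the state $q$ has the arrow $(\{X:p\cdot X\in\P_i\},p,i)$. We take the operator $J^\infty$. States decrease along a run, so every run is finite and \eqref{S1} holds for all sets.

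Let $\dg d$ be a degree that meets some $\P_i$. Let $m$ be the least such $i$ and write $\P_m=\{Z\}$. Consider the run of $(X,\infty)$ for $X\in\dg d$. Every position $(Y,q)$ after the first one satisfies $Y\in\P_q$, so $q\geq m$. No position with $q>m$ is terminal. Hence the run ends at $(Z,m)$, and $J^\infty(X)\eqT J^m(Z)$.
\end{proof}

\subsection{Ambiguous names}

From now on $(\P_e)_{e\in\N}$ is an effective enumeration of \emph{all} the $\Pi^0_2$ classes, with $\P_0=\cantor$. We think of $e$ as a name for the members of $\P_e$. A short name may now fit several sets of the same degree. A run that finds this out has to move to a longer name, so there is no obvious reason for it to end.

We make long names very expensive. A run that has only used cheap arrows stays close, in terms of translations, to the set it should reach. The arrow towards that set is then cheaper than any arrow towards a very long name.

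\begin{theorem}\label{thm_nameable}
There is an operator that satisfies \eqref{S1} and \eqref{S2} for all sets of nameable degree.
\end{theorem}

\begin{proof}
Fix a computable nondecreasing function $F$ such that $F(m)>m$, and $F(m)\geq c(p,p')$ for all $p,p'\leq m$, where $c$ is the function of \eqref{compose}. Write $F^k$ for its $k$-th iterate and put
\[
H(j)=F^{2^j}(j).
\]

\noindent\textbf{The network.} The states are the binary strings. A state $\sigma$ of length $e$ has two kinds of arrows, labelled by triples $(j,p,w)$.
\begin{itemize}
\item \emph{Down arrows}, for $j<e$ with $\sigma(j)=0$, any $p$, and $w=0$. The class is $\{X:p\cdot X\in\P_j\}$, the translation is $p$, and the next state is $\sigma\res j$.
\item \emph{Up arrows}, for $j>e$ and any $p,w$. The class is
\[
\{X:\ p\cdot X\in\P_j,\ \ w\cdot X\in\P_e\ \text{ and }\ w\cdot X\neq X\},
\]
the translation is $p$, and the next state is $\sigma 10^{j-e-1}$.
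\end{itemize}
These classes are uniformly $\Pi^0_2$, and in both cases the next state has length $j$. The \emph{cost} of the arrow $(j,p,w)$ is $\max(H(j),p,w)$. There are finitely many arrows of each cost, and we list the arrows of $\sigma$ by nondecreasing cost. Our operator is $J^\varepsilon$, where $\varepsilon$ is the empty string.

Fix a nameable degree $\dg d$. Call $e$ \emph{void}, \emph{exact} or \emph{ambiguous} according to whether $\P_e$ has no member, one member or several members in $\dg d$. Let $e_0$ be the least exact number, and let $Z$ be the member of $\P_{e_0}$ in $\dg d$. Let $\sigma_0$ be the string of length $e_0$ whose ones are at the ambiguous numbers. By Lemma \ref{lem_network}, it suffices to show that the run of $(X,\varepsilon)$ ends at $(Z,\sigma_0)$ for every $X\in\dg d$.

Say that a position $(Y,\sigma)$ is \emph{sound} if $Y\in\dg d\cap\P_{|\sigma|}$ and every $i$ with $\sigma(i)=1$ is ambiguous. The position $(X,\varepsilon)$ is sound. An available up arrow exhibits two members of $\P_{|\sigma|}$ in $\dg d$, so both kinds of arrows preserve soundness. Since $e_0$ is not ambiguous, we have:
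\begin{equation}\label{home}
\text{if $(Y,\sigma)$ is sound, $|\sigma|>e_0$ and $p\cdot Y=Z$, then the down arrow $(e_0,p,0)$ is available.}
\end{equation}

\noindent\textbf{A finite run ends at $(Z,\sigma_0)$.} Let $(Y,\sigma)$ be sound and terminal, and let $e=|\sigma|$. By \eqref{home}, $e\leq e_0$. If $e<e_0$, then $e$ is neither void nor exact. So $\P_e$ has a member other than $Y$ in $\dg d$, and an up arrow with $j=e_0$ is available, which is impossible. Hence $e=e_0$ and $Y=Z$. For $j<e_0$, if $\sigma(j)=1$ then $j$ is ambiguous by soundness. If $\sigma(j)=0$ then $j$ is void, since no down arrow is available. So $\sigma=\sigma_0$.

\medskip
\noindent\textbf{No state occurs twice in a run.} Attach to $\sigma$ the rational number with binary expansion $0.\sigma1$. A down arrow replaces $0.\tau0\xi1$ by $0.\tau1$, and an up arrow replaces $0.\sigma1$ by $0.\sigma10^{k}1$. In both cases the number strictly increases.

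\medskip
\noindent\textbf{The run is finite.} Suppose that the run of $(X,\varepsilon)$ is infinite. As its states are distinct, their lengths tend to infinity. Discard an initial part so that the remaining positions $(Y_0,\tau_0),(Y_1,\tau_1),\ldots$ all satisfy $|\tau_k|>e_0$. Choose $m\geq H(e_0)$ such that $p\cdot Y_0=Z$ for some $p\leq m$. We show by induction on $k$ that
\begin{equation}\label{near}
p\cdot Y_k=Z\ \text{ for some }p\leq F^k(m),\qquad\text{and}\qquad H(|\tau_{k+1}|)\leq F^k(m).
\end{equation}
Assume the first statement for $k$, with witness $p$. By \eqref{home}, an arrow of cost at most $F^k(m)$ is available at $(Y_k,\tau_k)$. So the arrow $(j,p',w)$ that is actually taken has cost at most $F^k(m)$. Since $j=|\tau_{k+1}|$, this is the second statement. It also gives $p'\leq F^k(m)$. Now $p'\cdot Y_k=Y_{k+1}$, so $c(p',p)\cdot Y_{k+1}=Z$ by \eqref{compose}, and $c(p',p)\leq F^{k+1}(m)$. This is the first statement for $k+1$.

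The $2^m$ strings $\tau_1,\ldots,\tau_{2^m}$ are distinct, and only $2^m-1$ strings have length less than $m$. So $j=|\tau_{k+1}|\geq m$ for some $k<2^m$. By \eqref{near},
\[
H(j)\leq F^k(m)<F^{2^m}(m)\leq F^{2^j}(j)=H(j),
\]
a contradiction.
\end{proof}

Together with Example \ref{ex_delta}, this proves Theorem C.

\section{When invariance is out of reach}\label{sec_limits}

Here we justify the negative entries of Table \ref{new}, and show why the method stops short of all degrees. The first two arguments are known, and we include them for comparison.

The reductions that witness \eqref{S2} in our proofs depend on the first live link and on the balls that are stopped forever. This dependence cannot be removed, even on the single degree $\dg 0'$. The following local form of Lachlan's theorem \cite{Lac75} is, as far as we know, due to Bard and Lutz (see \cite{Lut21}).

\begin{proposition}
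Let $J=J_d$ and $X=\halt$. Assume that there is a computable function $u$ such that $J(p\cdot X)=\Phi_{u(p)}^{J(X)}$ whenever $p\cdot X$ is defined. Then $J(X)\eqT X$ or $J(X)\eqT X'$.
\end{proposition}

\begin{proof}
Suppose first that for each $n\notin W_d^X$, some prefix of $X$ has no extension $\tau$ with $n\in W_d^\tau$. Then the complement of $W_d^X$ is c.e.\ in $X\oplus\halt$, so $J(X)\eqT X$.

Otherwise, fix $n\notin W_d^X$ such that every prefix of $X$ has an extension $\tau$ with $n\in W_d^\tau$. Given $e$, put $Y_e=X$ if $e\notin X'$. If $\Phi_e^X(e)$ halts in exactly $s$ steps, let $\tau$ be the first such extension of $X\res s$ that is found, and let $Y_e$ be $\tau$ followed by $X$. With either $X$ or $Y_e$ as oracle, one can test whether this computation halts within $k$ steps. If it does not, then $X(k)=Y_e(k)$. If it does, then one can find $\tau$. So from $e$ one computes $p$ with $p\cdot X=Y_e$. Since $e\in X'$ if and only if $n\in W_d^{Y_e}$, the assumption gives $X'\leT J(X)$.
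\end{proof}

Invariance cannot be strengthened to monotonicity either. This is the argument of \cite{SS88}, carried out below $\halt$.

\begin{proposition}
No operator satisfies \eqref{S1} and preserves $\leT$ on the sets computable from $\halt$.
\end{proposition}

\begin{proof}
Let $J$ be such an operator. The set $C=J(\emptyset)$ is c.e.\ and not computable. By the Posner--Robinson theorem \cite{PR81}, there is $G$ such that $C\oplus G\eqT G'\eqT\halt$. Then $J(G)$ computes $G$ and $J(\emptyset)$, hence $G'$, which contradicts \eqref{S1}.
\end{proof}

Finally, our networks select one set in each degree that they handle, and this is impossible on a cone.

\begin{proposition}
For every $Z$, the set of $Y$ such that $Z\oplus Y$ has nameable degree has measure $0$.
\end{proposition}

\begin{proof}
Let $\mathcal{S}_e$ be the set of $Y$ such that $\P_e$ has exactly one member of the degree of $Z\oplus Y$, and call this member $h(Y)$. Both $\mathcal{S}_e$ and $h$ are Borel and are unaffected by finite changes of $Y$. If $\mathcal{S}_e$ had positive measure, then by the zero-one law it would have measure $1$ and each bit of $h$ would be constant almost everywhere. Almost all the sets $Z\oplus Y$ would then have the same degree, whereas a degree is countable.
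\end{proof}

\section{Future work}\label{sec_future}

Besides Sacks' question for all sets, the following problems remain.
\begin{itemize}
\item Is the full Density Theorem degree-invariant? Theorem A is the case where the upper degree is $\dg 0'$. An arbitrary upper degree would have to permit the balls of the dead links.
\item Can the function of Theorem A be order-preserving? The Posner--Robinson argument does not apply, because the set $G$ need not have c.e.\ degree.
\item Is there an operator that satisfies \eqref{S1} and \eqref{S2} on all arithmetical sets, or on all hyperarithmetical sets?
\item Can the operator of Theorem C satisfy \eqref{S1} for all sets, as the one of Theorem B does? Lemma \ref{lem_network} says nothing about infinite runs.
\end{itemize}

\begin{thebibliography}{IMNN14}

\bibitem[Bar20]{Bar20}
V. Bard. Uniform Martin's conjecture, locally. \emph{Proc. Amer. Math. Soc.}, 148:5369--5380, 2020.

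\bibitem[CHM12]{CHM12}
S. Coskey, J. D. Hamkins, and R. Miller. The hierarchy of equivalence relations on the natural numbers under computable reducibility. \emph{Computability}, 1:15--38, 2012.

\bibitem[DM20]{DM20}
A. Day and A. Marks. On a question of Slaman and Steel. Preprint, 2020.

\bibitem[DS97]{DS97}
R. G. Downey and R. A. Shore. There is no degree invariant half-jump. \emph{Proc. Amer. Math. Soc.}, 125:3033--3037, 1997.

\bibitem[Fri57]{Fri57}
R. M. Friedberg. Two recursively enumerable sets of incomparable degrees of unsolvability. \emph{Proc. Nat. Acad. Sci. USA}, 43:236--238, 1957.

\bibitem[HR17]{HR17}
M. Hoyrup and C. Rojas. On the information carried by programs about the objects they compute. \emph{Theory Comput. Syst.}, 61:1214--1236, 2017. Numbering as in arXiv:1409.6977.

\bibitem[IMNN14]{IMNN14}
E. Ianovski, R. Miller, K. M. Ng, and A. Nies. Complexity of equivalence relations and preorders from computability theory. \emph{J. Symbolic Logic}, 79:859--881, 2014.

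\bibitem[JS72]{JS72}
C. G. Jockusch, Jr. and R. I. Soare. $\Pi^0_1$ classes and degrees of theories. \emph{Trans. Amer. Math. Soc.}, 173:33--56, 1972.

\bibitem[Lac75]{Lac75}
A. H. Lachlan. Uniform enumeration operations. \emph{J. Symbolic Logic}, 40:401--409, 1975.

\bibitem[Ler73]{Ler73}
M. Lerman. Admissible ordinals and priority arguments. In \emph{Cambridge Summer School in Mathematical Logic}, Lecture Notes in Math. 337, pages 311--344. Springer, 1973.

\bibitem[LS25]{LS25}
P. Lutz and B. Siskind. Part 1 of Martin's conjecture for order-preserving and measure preserving functions. \emph{J. Amer. Math. Soc.}, 38, 2025.

\bibitem[Lut21]{Lut21}
P. Lutz. \emph{Results on Martin's Conjecture}. PhD thesis, University of California, Berkeley, 2021.

\bibitem[MSS16]{MSS16}
A. Marks, T. A. Slaman, and J. R. Steel. Martin's conjecture, arithmetic equivalence, and countable Borel equivalence relations. In \emph{The Cabal Seminar, Volume III}. Cambridge University Press, 2016.

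\bibitem[Muc56]{Muc56}
A. A. Muchnik. On the unsolvability of the problem of reducibility in the theory of algorithms. \emph{Dokl. Akad. Nauk SSSR}, 108:194--197, 1956.

\bibitem[Pos44]{Pos44}
E. L. Post. Recursively enumerable sets of positive integers and their decision problems. \emph{Bull. Amer. Math. Soc.}, 50:284--316, 1944.

\bibitem[PR81]{PR81}
D. B. Posner and R. W. Robinson. Degrees joining to $\dg 0'$. \emph{J. Symbolic Logic}, 46:714--722, 1981.

\bibitem[Sac64]{Sac64}
G. E. Sacks. The recursively enumerable degrees are dense. \emph{Ann. of Math.}, 80:300--312, 1964.

\bibitem[Sac66]{Sac66}
G. E. Sacks. \emph{Degrees of Unsolvability}. Second edition, Princeton University Press, 1966.

\bibitem[Sac90]{Sac90}
G. E. Sacks. \emph{Higher Recursion Theory}. Springer, 1990.

\bibitem[Soa87]{Soa87}
R. I. Soare. \emph{Recursively Enumerable Sets and Degrees}. Springer, 1987.

\bibitem[SS88]{SS88}
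T. A. Slaman and J. R. Steel. Definable functions on degrees. In \emph{Cabal Seminar 81--85}, Lecture Notes in Math. 1333, pages 37--55. Springer, 1988.

\bibitem[Ste82]{Ste82}
J. R. Steel. A classification of jump operators. \emph{J. Symbolic Logic}, 47:347--358, 1982.

\bibitem[SV14]{SV14}
V. Yu. Shavrukov and A. Visser. Uniform density in Lindenbaum algebras. \emph{Notre Dame J. Formal Logic}, 55:569--582, 2014.

\bibitem[Yat66]{Yat66}
C. E. M. Yates. On the degrees of index sets. \emph{Trans. Amer. Math. Soc.}, 121:309--328, 1966.

\bibitem[Yat69]{Yat69}
C. E. M. Yates. On the degrees of index sets II. \emph{Trans. Amer. Math. Soc.}, 135:249--266, 1969.

\end{thebibliography}

\end{document}
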